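\documentclass[11pt]{amsart}
\usepackage[margin=1.15in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[T1]{fontenc}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Ga}{\Gamma}
\newcommand{\ga}{\gamma}
\newcommand{\fa}{\mathfrak a}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\cL}{\mathcal L}
\newcommand{\cG}{\mathcal G}
\newcommand{\cP}{\mathcal P}
\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\sfp}{\mathsf p}
\newcommand{\sfP}{\mathsf P}
\newcommand{\one}{\mathbf 1}
\newcommand{\opp}{\operatorname{i}}
\newcommand{\e}{\varepsilon}

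\begin{document}

\title[Counting on non-amenable covers]{Orbital counting and matrix coefficients on non-amenable covers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\Ga_0$ be a Zariski dense Borel Anosov subgroup of a semisimple real algebraic group $G$, and let $\Ga<\Ga_0$ be an infinite normal subgroup whose quotient is a non-elementary hyperbolic group. We prove that the number of points of a $\Ga$-orbit in a Riemannian ball of radius $T$ is asymptotic to $c\,e^{\delta T}T^{-3/2}$. The same law holds for covers of closed negatively curved manifolds with such deck groups.

We also find the asymptotics of matrix coefficients of $L^2(\Ga\backslash G)$ in symmetric directions. The polynomial factor is $t^{-(\operatorname{rank}G+2)/2}$, the transverse profile is Gaussian, and the limit is not a product of two measures.

To prove these results, we show that the multivariable Poincar\'e series of $\Ga$ has a square-root branch point. The logarithm of a Green function solves a nonlinear equation in a Banach space of H\"older cocycles, and this equation has a fold at the critical exponent.
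\end{abstract}

\maketitle

\section{Introduction}

We determine the orbital counting function and the decay of matrix coefficients for regular covers whose deck group is an arbitrary non-elementary hyperbolic group. The base is either a locally symmetric space of any rank defined by a Borel Anosov subgroup or, for the counting theorem, a closed negatively curved manifold. In every case the correction to exponential orbit growth is $T^{-3/2}$.

For the fundamental group of a closed negatively curved manifold, Margulis \cite{Mar} proved that orbit growth is purely exponential. Roblin \cite{Rob} extended this to groups with a finite mixing Bowen--Margulis--Sullivan (BMS) measure. For $\mathbb Z^d$-covers, Pollicott--Sharp \cite{PS} found the correction $T^{-d/2}$, and Oh--Pan \cite{OP} proved \emph{local mixing}: suitably rescaled correlations converge to a product of two measures.

In higher rank, local mixing and purely exponential growth were established for Borel Anosov subgroups by Sambarino \cite{Sam} and Chow--Sarkar \cite{CS}; see also Edwards--Lee--Oh \cite{ELO}. Kim--Oh--Pan \cite{KOP} obtained both for cusped positive representations. These results rest on a finite measure for a base flow. For general transverse subgroups, Edwards--Lee--Oh \cite{ELO2} derive counting theorems under the assumption of BMS local mixing.

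Infinite normal subgroups of Anosov groups are transverse, but those with non-amenable quotient behave differently. In rank one their critical exponent is smaller than that of the ambient group \cite{Bro,CDS}. For the quotients studied here the Poincar\'e series converges at the critical exponent (Proposition~\ref{prop:green}), so no recurrent flow is available. To our knowledge, no asymptotic formula for orbit growth was known for such covers, even of a closed hyperbolic surface.

\subsection*{Setting}
Let $G$ be a connected semisimple real algebraic group without compact factors, with Cartan decomposition $G=K(\exp\fa^+)K$ and Cartan projection $\mu:G\to\fa^+$. Let $r=\dim\fa$ and $M=Z_K(\fa)$. Denote by $\opp$ the opposition involution and by $\varrho$ the sum of the positive roots, with multiplicity. Write $a_v=\exp v$.

Let $\Ga_0<G$ be a Zariski dense \emph{Borel Anosov} subgroup. This means that $\Ga_0$ is finitely generated and that $\alpha(\mu(\ga))\ge c|\ga|-C$ for all simple roots $\alpha$, where $|\cdot|$ is a word length. Such a group is hyperbolic \cite{KLP,BPS}, and its limit cone $\mathscr L$ lies in $\operatorname{int}\fa^+\cup\{0\}$. We fix
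\[
\text{an infinite normal subgroup $\Ga<\Ga_0$ such that $Q:=\Ga_0/\Ga$ is non-elementary hyperbolic.}
\]
For instance, $\Ga_0$ may be a Hitchin group and $Q$ a non-abelian free group or a surface group of lower genus at least two. Every non-elementary hyperbolic group occurs as $Q$ for a suitable free group $\Ga_0$.

\subsection*{Orbital counting}
Let $d$ be the distance on $G/K$ given by the Killing form.

\begin{theorem}\label{thm:count}
Let $\delta$ be the critical exponent of $\Ga$. For every $o\in G/K$ there is $c>0$ such that
\[
\#\{\ga\in\Ga: d(o,\ga o)\le T\}\sim c\,\frac{e^{\delta T}}{T^{3/2}}\qquad(T\to\infty).
\]
\end{theorem}

The exponent $3/2$ depends neither on $Q$ nor on the rank. It also appears in variable curvature.

\begin{theorem}\label{thm:manifold}
Let $\Ga_0$ be the fundamental group of a closed negatively curved manifold with universal cover $X$. Let $\Ga<\Ga_0$ be an infinite normal subgroup with non-elementary hyperbolic quotient and critical exponent $\delta$. For every $o\in X$ there is $c>0$ such that $\#\{\ga\in\Ga:d(o,\ga o)\le T\}\sim c\,e^{\delta T}T^{-3/2}$.
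\end{theorem}

The exponent is familiar from return probabilities. It was found by Lalley \cite{Lal} for finite range random walks on free groups, by Gou\"ezel--Lalley \cite{GL} and Gou\"ezel \cite{Gou} for symmetric walks on Fuchsian and hyperbolic groups, and by Ledrappier--Lim \cite{LL} for the heat kernel on the universal cover of a closed negatively curved manifold. The last three works find the Green function asymptotics for real parameters and then use self-adjointness in a Tauberian argument. A geodesic flow supplies no such self-adjoint operator, and in higher rank one must also control complex transverse parameters.

\subsection*{Matrix coefficient asymptotics}
Call $\psi\in\fa^*$ \emph{critical} if it is positive on $\mathscr L\smallsetminus\{0\}$ and $\sum_{\ga\in\Ga}e^{-\kappa\psi(\mu(\ga))}$ has abscissa of convergence $\kappa=1$.

\begin{theorem}\label{thm:mixing}
Let $\psi$ be critical with $\psi\circ\opp=\psi$. There are $u\in\mathscr L$ with $\psi(u)=1$, a positive definite quadratic form $I$ on $\ker\psi$, and a nonzero positive bilinear form $\mathfrak B$ on $C_c(\Ga\backslash G)^M$ such that, for all $w\in\ker\psi$ and $f_1,f_2\in C_c(\Ga\backslash G)^M$,
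\[
\lim_{t\to\infty}t^{\frac{r+2}2}\,e^{(\varrho-\psi)(tu+\sqrt t\,w)}\int_{\Ga\backslash G}f_1(xa_{tu+\sqrt t\,w})f_2(x)\,dx=e^{-I(w)}\,\mathfrak B(f_1,f_2).
\]
The form $\mathfrak B$ is not a product of two linear functionals.
\end{theorem}

For the groups of \cite{CS,KOP} the power is $t^{(r-1)/2}$ and the limit is a product of Burger--Roblin measures. On our covers a rescaled limit still exists, but local mixing in the strict sense of \cite{OP} fails.

\begin{remark}
The condition $\psi\circ\opp=\psi$ is vacuous when $\opp$ is trivial, for example for products of rank-one groups and for $\operatorname{Sp}_{2n}(\R)$. It always holds for the form that governs Theorem~\ref{thm:count}. We do not treat other forms or base groups with cusps, and we give no error term.
\end{remark}

\subsection*{Main ideas of the proof}
We write the Poincar\'e series of $\Ga$ as a Green function $V_z$ on $\Ga_0\times Q$, depending on $z\in\fa^*_\C$. It solves a linear equation $V=\cL_zV+\text{source}$ whose steps in $Q$ are bounded and whose weights have infinite memory.

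We first prove Ancona inequalities \cite{Anc} and a boundary Harnack principle, uniformly up to the critical parameter. The sphere bound and the random barriers used here are due to Gou\"ezel \cite{Gou}. Bispo--Stadlbauer \cite{BS} proved inequalities of this kind for extensions of Gibbs--Markov maps by hyperbolic groups. We give complete proofs for our model.

The new step concerns $U=\log V$. It lies in a Banach space of functions with H\"older increments, on which the equation for $U$ is analytic. We show that its linearization at the critical parameter is Fredholm of index zero with one-dimensional kernel, and that the second-order term is a positive variance. The solutions therefore form a fold, and $V_z=A_0(z)-A_1(z)\sqrt{\Lambda(z)}$ with $A_0,A_1,\Lambda$ holomorphic. This equation takes the place of the finite algebraic system used by Lalley \cite{Lal} on free groups. Fourier inversion then gives a local limit theorem for Cartan projections.

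\subsection*{Organization of the paper}
Section~\ref{sec:general} states a general local limit theorem and checks its hypotheses. Part~1 constructs and estimates the Green function. Part~2 determines its singularities. Part~3 proves the local limit theorem and deduces the results above.

\subsection*{Notation}
We write $f\ll g$ if $f\le Cg$ for a constant $C$, and $f\asymp g$ if $f\ll g\ll f$. In a hyperbolic group, $|\cdot|$ is the word length, $d$ the left-invariant word metric, $B(c,n)$ an open ball, and $(x|y)_z$ the Gromov product, with $(x|y)=(x|y)_e$. The letters $h,h'$ always denote generators.

\section{A general local limit theorem and examples}\label{sec:general}

Let $\Ga_0$ be a non-elementary hyperbolic group and $\pi:\Ga_0\to Q$ a homomorphism onto a non-elementary hyperbolic group, with infinite kernel $\Ga$. Being infinite and normal, $\Ga$ is non-elementary. Fix a finite symmetric generating set of $\Ga_0$, use its image in $Q$, and let $\delta_0$ be a hyperbolicity constant for both groups. Put $\overline\Ga_0=\Ga_0\cup\partial\Ga_0$.

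Let $\fa$ be a real vector space of dimension $r\ge1$, let $\mu:\Ga_0\to\fa$ be a map, let $\psi\in\fa^*$, and put $\ell=\psi\circ\mu$. Assume, for some $c,C>0$:
\begin{enumerate}
\item[(H1)] $\|\mu(h\ga h')-\mu(\ga h')-\mu(h\ga)+\mu(\ga)\|\le Ce^{-c|\ga|}$;
\item[(H2)] $\ell(\ga^{-1})=\ell(\ga)\ge c|\ga|-C$;
\item[(H3)] $\sum_{\ga\in\Ga}e^{-\kappa\ell(\ga)}$ has abscissa of convergence $1$;
\item[(H4)] the vectors $\lambda(\ga)=\lim_n\mu(\ga^n)/n$, $\ga\in\Ga$, generate a dense subgroup of $\fa$.
\end{enumerate}

\begin{theorem}[Local limit theorem]\label{thm:llt}
There are $u\in\fa$ with $\psi(u)=1$, a positive definite quadratic form $I$ on $\ker\psi$, and nonzero finite measures $\omega_q$ $(q\in Q)$ on $\partial\Ga_0\times\partial\Ga_0$ with the following properties.
\begin{enumerate}
\item For $\Phi\in C_c(\fa\times\overline\Ga_0\times\overline\Ga_0)$, as $t\to\infty$ and uniformly in $w\in\ker\psi$,
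\[
t^{\frac{r+2}2}\sum_{\pi(\ga)=q}e^{-\ell(\ga)}\,\Phi\bigl(\mu(\ga)-tu-\sqrt t\,w,\ga,\ga^{-1}\bigr)=e^{-I(w)}\int\Phi\,dv\,d\omega_q+o(1).
\]
\item The measure $\omega_e$ is not a product measure.
\item There is an analytic function $S_0$ near $0$ in $u^\perp=\{\zeta\in\fa^*:\zeta(u)=0\}$, with $S_0(0)=1$ and $dS_0(0)=0$, such that $\sum_{\ga\in\Ga}e^{-(S_0(\zeta)\psi+\zeta)(\mu(\ga))}<\infty$.
\end{enumerate}
\end{theorem}

\begin{lemma}\label{lem:examples}
Conditions {\rm(H1)--(H4)} hold in the setting of Theorem~\ref{thm:mixing}. They also hold in the setting of Theorem~\ref{thm:manifold}, with $\fa=\R$, $\mu(\ga)=d(o,\ga o)$ and $\psi(v)=\delta v$.
\end{lemma}

\begin{proof}
Conditions (H2) and (H3) are immediate in both cases. In the first case, take for each simple root $\alpha$ a proximal representation $\tau$ whose highest weight is a multiple of the corresponding fundamental weight \cite{Tits}, with a $K$-invariant norm for which $\exp\fa$ is symmetric. The functions $\log\|\tau(\cdot)\|$ are coordinates for $\mu$. We have $\tau(\ga)=\|\tau(\ga)\|(v\otimes f+O(e^{-c|\ga|}))$ with a unit vector $v$ and a unit covector $f$. Hence
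\[
\log\|\tau(h\ga h')\|=\log\|\tau(\ga)\|+\log\|\tau(h)v\|+\log\|f\circ\tau(h')\|+O(e^{-c|\ga|}),
\]
also when $h$ or $h'$ is the identity, and (H1) follows. The Zariski closure of $\Ga$ is normal in $G$ and unbounded in every simple factor, so $\Ga$ is Zariski dense. Benoist \cite{Ben} proved that the Jordan projections of such a group generate a dense subgroup of $\fa$, which is (H4).

In the second case, rescale $X$ to be CAT$(-1)$. Then $e^{-(x|y)_o}$ satisfies the triangle inequality \cite{NS}. The expression in (H1) equals $2(h^{-1}o|\ga o)_o-2(h^{-1}o|\ga h'o)_o$. These two products are bounded, and $(\ga o|\ga h'o)_o\ge d(o,\ga o)-C$, so (H1) holds. The limit set of $\Ga$ is the sphere $\partial X$. A group whose limit set has a nontrivial connected component has non-arithmetic length spectrum \cite[Proposition~1.6]{Rob}, which is (H4).
\end{proof}

\part{The Green function}

\section{A Markov model for the cover}

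\subsection{H\"older functions}
Summing (H1) along geodesics shows that $\mu(h\ga)-\mu(\ga)$ and $\mu(\ga h)-\mu(\ga)$ are bounded, and that
\begin{equation}\label{add}
\mu(xy)=\mu(x)+\mu(y)+O_K(1)\qquad\text{if }(x^{-1}|y)\le K.
\end{equation}
Finitely many values of $\mu$ do not affect Theorem~\ref{thm:llt}, so we assume that $\mu(e)=0$ and $\ell(\ga)\ge2$ for $\ga\neq e$. Put $\sigma(x,s)=\mu(xs)-\mu(x)$.

For $\alpha>0$ and $F:\Ga_0\to\C$, set
\[
|F|_\alpha=\sup_{x,h}e^{\alpha\ell(x)}|F(hx)-F(x)|,\qquad\|F\|_\alpha=\|F\|_\infty+|F|_\alpha,
\]
and let $C^\alpha$ be the resulting Banach algebra. It is preserved by right translations. Removing the letters of $x$ one at a time and using \eqref{add} gives
\begin{equation}\label{holder}
|F(xy)-F(y)|\ll_K e^{-\alpha\ell(y)}|F|_\alpha\qquad\text{if }(x^{-1}|y)\le K.
\end{equation}
Fix $\alpha_0>0$ so small that $\sigma(\cdot,s)\in C^{\alpha_0}$ for every $s$, and that $x\mapsto F(x^{-1})$ belongs to $C^{\alpha_0}$ whenever $F$ is Lipschitz for a fixed visual metric on $\overline\Ga_0$.

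\subsection{The descending chain}

\begin{lemma}\label{lem:pp}
Let $H'$ be a non-elementary subgroup of a hyperbolic group $H$. There is $K_1$ such that, for every $n$, some finite set $\mathsf F\subset H'$ of elements longer than $n$ has the following property. Given $x_1,x_2,y_1,y_2\in H$, there is $f\in\mathsf F$ with $(x_i^{-1}|fy_j)\le K_1$ and $(f^{-1}|y_j)\le K_1$ for all $i,j$.
\end{lemma}

\begin{proof}
Take large powers of five elements of $H'$ with ten distinct fixed points. For a fixed large $K_0$, each of the four conditions $(x_i^{-1}|f)\le K_0$, $(f^{-1}|y_j)\le K_0$ excludes at most one of them. For a remaining $f$, the product $(f|fy_j)$ is large, so $(x_i^{-1}|fy_j)\le K_0+\delta_0$.
\end{proof}

Apply the lemma to $\Ga<\Ga_0$. By \eqref{add} and (H2), there is an even integer $\rho$ such that
\begin{equation}\label{rho}
\ell(xs)-\ell(x)\ge2\qquad\text{whenever }|s|\ge\rho/2\text{ and }(x^{-1}|s)\le K_1+\delta_0 .
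\end{equation}
Take $\mathsf F\subset\Ga$ for $n=\rho+2K_1$. We say that $\ga$ \emph{continues} $x$ if $|\ga|\ge\rho$ and $(x^{-1}|\ga)\le K_1$. Thus, for all $x$ and $\ga$, some $f\ga$ with $f\in\mathsf F$ continues $x$, and $\pi(f\ga)=\pi(\ga)$.

Let $S=\{s\in\Ga_0:|s|\le\rho\}$ and $\chi(t)=\min\{1,\max\{t-1,0\}\}$. For $s\in S$, put $\sfp(e,s)=0$ and
\[
\sfp(y,s)=\frac{\chi(\ell(y)-\ell(ys^{-1}))}{\sum_{s'\in S}\chi(\ell(y)-\ell(ys'^{-1}))}\qquad(y\ne e).
\]
The denominator is at least $1$, as one sees by taking $s'$ to be a terminal segment of $y$ of length $\min\{\rho,|y|\}$. Hence $\sfp(\cdot,s)\in C^{\alpha_0}$.

The \emph{descending chain} moves from $y$ to $ys^{-1}$ with probability $\sfp(y,s)$. Each move lowers $\ell$ by at least $1$, so the trajectories are uniform quasi-geodesics ending at $e$. Let $\sfP(x,\ga)$ be the probability that the chain started at $x\ga$ visits $x$. In particular $\sfP(e,\ga)=1$.

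\begin{lemma}\label{lem:chain}
\begin{enumerate}
\item If $\sfP(x,\ga)>0$, then $(x^{-1}|\ga)\ll1$.
\item If $\ga$ continues $x$, the chain can go from $x\ga$ to $x$ in at most $|\ga|$ moves, each of probability at least $1/\#S$. Moreover $\sfP(x,\ga)\gg1$.
\item $|\sfP(hx,\ga)-\sfP(x,\ga)|\ll e^{-\alpha_0\ell(x)}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (1) is the Morse lemma. For (2), cut a geodesic word for $\ga$ into blocks of length between $\rho/2$ and $\rho$, and apply \eqref{rho} to each block. This works as soon as $|\ga|\ge\rho$ and $(x^{-1}|\ga)\le K_1+\delta_0$, and it settles the case of bounded $|\ga|$. If $\ga$ is long, every trajectory from $x\ga$ visits a point $x\ga'$ with $\ga'$ at bounded distance from the prefix of $\ga$ of some fixed large length. Then $|\ga'|$ is bounded, $|\ga'|\geq\rho$ and $(x^{-1}|\ga')\le K_1+\delta_0$, so the previous case applies.

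For (3), couple the chains from $x\ga$ and $hx\ga$ so that they use the same $s$ for as long as possible. At a position $y$ they separate with probability $O(e^{-\alpha_0\ell(y)})$. Only positions with $\ell(y)\ge\ell(x)-O(1)$ matter, and the sum over them is geometric.
\end{proof}

\subsection{The transfer operator}
For $z\in\fa^*_\C$ and $Y:\Ga_0\times Q\to\C$, define
\[
\cL_zY(x,a)=\sum_{s\in S}\sfp(xs,s)\,e^{-z(\sigma(x,s))}\,Y(xs,a\pi(s)).
\]
A \emph{path} from $(x,a)$ is a finite sequence of such steps with $\sfp(xs,s)>0$, and its \emph{weight} is the product of the coefficients. Every step raises $\ell(x)$ by an amount in $[1,O(1)]$ and moves $a$ by at most $\rho$.

Unless stated otherwise, $z=\kappa\psi$ with $\kappa\in[1,2]$, and implied constants do not depend on $\kappa$. We write $\cL_\kappa$ for $\cL_{\kappa\psi}$ and put $\cG_\kappa=\sum_{n\ge0}\cL_\kappa^n$. The Green function with source $\varphi\in C^\alpha$ at $q\in Q$ is
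\begin{equation}\label{V}
V_q^\varphi(x,a):=\cG_\kappa(\varphi\otimes\one_q)(x,a)=\sum_{\pi(\ga)=a^{-1}q}\sfP(x,\ga)\,e^{-\kappa(\ell(x\ga)-\ell(x))}\varphi(x\ga).
\end{equation}
Put $g(q)=g_\kappa(q)=\sum_{\pi(\ga)=q}e^{-\kappa\ell(\ga)}$. Then $g(q^{-1})=g(q)$ by (H2), and $g(hq)\asymp g(q)\asymp g(qh)$.

\begin{lemma}\label{lem:V}
For $0<\alpha\le\alpha_0$ we have $V_q^1(x,a)\asymp g(a^{-1}q)$ and $\|V_q^\varphi(\cdot,a)\|_\alpha\ll\|\varphi\|_\alpha\,g(a^{-1}q)$.
\end{lemma}

\begin{proof}
The upper bounds in the supremum norm follow from Lemma~\ref{lem:chain}(1) and \eqref{add}. For the lower bound, use the terms $f\ga$ that continue $x$ and Lemma~\ref{lem:chain}(2). When $x$ is replaced by $hx$, the three quantities $\sfP(x,\ga)$, $\ell(x\ga)-\ell(x)$ and $\varphi(x\ga)/\|\varphi\|_\alpha$ in a contributing term change by $O(e^{-\alpha\ell(x)})$. This follows from Lemma~\ref{lem:chain}(3), (H1) and \eqref{add}.
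\end{proof}

\begin{proposition}\label{prop:green}
For $\kappa\in[1,2]$ we have
\[
g(e)\asymp1,\qquad g(q)g(q')\ll g(qq'),\qquad\sum_{|q|=n}g(q)^2\ll1 .
\]
Moreover $E(\kappa):=\sum_qg_\kappa(q)^2$ is finite for $\kappa>1$.
\end{proposition}

\begin{proof}
Let $\kappa>1$, so that $g$ is finite by (H3), and put $\bar g=g/g(e)$. Call a path from $(e,e)$ that ends over $e\in Q$ a loop. Counting loops with a marked time and using Lemma~\ref{lem:V} gives $E(\kappa)\ll\sum_{\ga\in\Ga}(1+\ell(\ga))e^{-\kappa\ell(\ga)}<\infty$.

Cut paths at their first visit to $q$. By Lemma~\ref{lem:V}, the paths from $(e,e)$ that end at their first visit to $q$ have total weight $\asymp\bar g(q)$. Continuing them to $qq'$ gives $\bar g(q)\bar g(q')\ll\bar g(qq')$.

Let $b_n=\sum_{|q|=n}\bar g(q)^2$. Given $|q|=n$ and $|q'|=n'$, Lemma~\ref{lem:pp} for $Q$ provides $f$ such that $qfq'$ is at bounded distance from an element $q''$ of length $n+n'$, with $q$ close to $[e,q'']$. The map $(q,q')\mapsto q''$ has bounded multiplicity, so $b_nb_{n'}\le Cb_{n+n'}$. Since $\sum b_n<\infty$, this forces $b_n\le C$.

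It remains to bound $g(e)\ge1$ from above as $\kappa\downarrow1$. Fix $q\neq e$. The loops that visit $q$ have weight $\ll\bar g(q)g(q)$. A loop that avoids $q$ can be extended to a first visit to $q$ by $O_q(1)$ steps of weight $\gg_q1$, by Lemma~\ref{lem:chain}(2). These loops therefore have weight $\ll_q\bar g(q)\ll_q1$. Dividing by $g(e)$ gives $1\le C_q/g(e)+C\bar g(q)^2$. If $g_\kappa(e)\to\infty$, then $\liminf\bar g(q)^2\ge1/C$ for every $q\ne e$, which contradicts $b_n\le C$ for large $n$. The case $\kappa=1$ follows by monotone convergence.
\end{proof}

\section{Ancona inequalities}

We say that a path has an \emph{$n$-detour near $m\in Q$} if its projection to $Q$ contains a subpath, between points $a'$ and $b'$, that avoids a ball $B(c,n)$ with
\[
d(c,m)\le11n,\qquad a',b'\in B(c,5n),\qquad(a'|b')_c\le2\delta_0 .
\]

\begin{proposition}\label{prop:detour}
There is $K_2$ such that, for all $x\in\Ga_0$ and $a,b,m\in Q$, the paths from $(x,a)$ to $b$ having an $n$-detour near $m$ for some $n\ge K_2$ have total weight at most $\frac12V_b^1(x,a)$.
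\end{proposition}

\begin{proof}
We first show that, for every $k$, the paths from $(x',a')$ to $b'$ that avoid $B(c,n)$ have weight $O_k(e^{-kn})$, for $a',b',c$ as above and $n$ large. Translate so that $c=e$.

For $\lambda<1$ close to $1$, give an edge of the Cayley graph at distance $j$ from $e$ the length $\lambda^j$. The resulting metric satisfies $d_\lambda(y,y')\asymp\lambda^{(y|y')}$ for $y\ne y'$ \cite[Chapter~11]{CDP}. Put $D=d_\lambda(a',\cdot)$. Then $D(b')\gg1$, and a step ending at $y$ changes $D$ by at most $C_0\lambda^{|y|}$.

Divide $[0,D(b')]$ into $2N+1$ equal intervals, and choose $t_i$ uniformly and independently in the $2i$-th one, for $1\le i\le N$. Put
\[
A_i=\{y:|y|\ge n,\ |D(y)-t_i|\le C_0\lambda^{|y|}\},\qquad A_0=\{a'\},\qquad A_{N+1}=\{b'\}.
\]
Each path under consideration visits $A_0,\dots,A_{N+1}$ in order. By Lemma~\ref{lem:V} and the Cauchy--Schwarz inequality, the total weight is
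\[
\ll_N\prod_{i=0}^N\Sigma_i^{1/2},\qquad\text{where }\Sigma_i=\sum_{y\in A_i,\ y'\in A_{i+1}}g(y^{-1}y')^2 .
\]
A given $y$ lies in $A_i$, $1\le i\le N$, with probability $O_N(\lambda^{|y|})$. If $n$ is large in terms of $N$, then $y\in A_i$ and $y'\in A_{i+1}$ imply $(y|y')\ll_N1$. For $1\le i<N$, the element $q=y^{-1}y'$ then has length at least $2n-O_N(1)$ and arises from $O_N(1+|q|)$ such pairs. Proposition~\ref{prop:green} gives
\[
\mathbb E\,\Sigma_i\ll_N\sum_{|q|\ge2n-O_N(1)}(1+|q|)\lambda^{|q|}g(q)^2\ll_N\lambda^n .
\]
Also $\mathbb E\,\Sigma_0\ll_N\sum_y\lambda^{|y|}g(a'^{-1}y)^2\ll_N\lambda^{-5n}$, and likewise for $\Sigma_N$. Choose the $t_i$ so that each $\Sigma_i$ is at most $N+2$ times its mean. The weight is then $O_N(\lambda^{(N-1)n/2-5n})$. Since $N$ is arbitrary, the claim follows.

Now there are $e^{O(n)}$ triples $(c,a',b')$. For each of them, $g(a^{-1}a')g(b'^{-1}b)\le e^{O(n)}g(a^{-1}b)$ by Proposition~\ref{prop:green}. The paths with an $n$-detour near $m$ thus have weight $O_k(e^{O(n)-kn})g(a^{-1}b)$. Take $k$ large and sum over $n\ge K_2$.
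\end{proof}

\begin{lemma}\label{lem:geom}
There is $K_3$ such that every path from $a$ to $b$ that avoids $B(m,K_3)$, where $(a|b)_m\le2\delta_0$, has an $n$-detour near $m$ for some $n\ge K_2$.
\end{lemma}

\begin{proof}
Let $m'$ be a vertex of $[a,b]$ at distance $O(\delta_0)$ from $m$. For a vertex $c$ of $[a,b]$, let $n(c)$ be its distance to the path. Choose $c$ maximizing $n(c)-d(c,m')/10$, and put $n=n(c)$. Then $n\ge K_3-O(\delta_0)$ and $d(c,m')\le10n$.

Let $c_\pm$ be the vertices of $[a,b]$ at distance $3n$ from $c$ on its two sides, or the endpoints if these come first. By maximality $n(c_\pm)\le1.3n$. Let $a',b'$ be points of the path nearest to $c_-,c_+$. Then $(a'|c_-)_c\geq n$, $(b'|c_+)_c\ge n$ and $(c_-|c_+)_c=0$. Hyperbolicity gives $(a'|b')_c\le2\delta_0$, so the subpath between $a'$ and $b'$ is the required detour.
\end{proof}

\begin{corollary}[Ancona inequality]\label{cor:ancona}
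If $m$ is within distance $K$ of $[a,b]$, then $g(a^{-1}b)\asymp_Kg(a^{-1}m)g(m^{-1}b)$.
\end{corollary}

\begin{proof}
We may assume that $m\in[a,b]$. At least half of the weight of the paths from $a$ to $b$ comes from paths that visit $B(m,K_3)$, which gives the upper bound. The lower bound is in Proposition~\ref{prop:green}.
\end{proof}

\section{A boundary Harnack principle}

Let $V=V_b^\varphi$, where $\varphi\in C^{\alpha_0}$ has positive infimum. The \emph{Doob chain} of $V$ moves from $(x,a)$ to $(xs,a\pi(s))$ with probability
\[
\cP_s(x,a)=\sfp(xs,s)\,e^{-\kappa\psi(\sigma(x,s))}\,\frac{V(xs,a\pi(s))}{V(x,a)},
\]
and is killed with probability $\varphi(x)\one_b(a)/V(x,a)$. Its law is the normalized weight of the paths ending at $b$, with terminal factor $\varphi$, so it is killed almost surely. Its transition operator is $\cP F=\cL_\kappa(VF)/V$. We record two properties.

\smallskip
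\noindent\emph{Steering.} If $\ga$ continues $x$ and $|\ga|\le N$, then with probability $\gg_N1$ the chain follows a particular path of at most $N$ steps from $(x,a)$ to $(x\ga,a\pi(\ga))$. This follows from Lemmas~\ref{lem:chain}(2) and~\ref{lem:V}.

\smallskip
\noindent\emph{Coupling.} The chains from $(x,a)$ and $(hx,a)$ can be coupled so that they make identical moves forever, except with probability $O(e^{-\alpha_0\ell(x)})$. Indeed, the transition probabilities are bounded in $C^{\alpha_0}$ by Lemma~\ref{lem:V}, and $\ell$ rises by at least $1$ at each step.

\smallskip
For $F:\Ga_0\times Q\to\C$ and a given $\alpha\le\alpha_0$, define the local variation
\[
[F]_a=|F(\cdot,a)|_\alpha+\max_h|F(e,ah)-F(e,a)| .
\]
Let $\|F\|_{\infty,a}$ be the supremum of $|F|$ over $\Ga_0\times B(a,2)$. Then $[FF']_a\ll[F]_a\|F'\|_{\infty,a}+\|F\|_{\infty,a}[F']_a$.

\begin{proposition}\label{prop:harnack}
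For each $\alpha\le\alpha_0$ there is $\vartheta\in(0,1)$ such that, for all $\varphi\in C^\alpha$ and $a,b,q\in Q$,
\[
\bigl[V_q^\varphi/V_b^1\bigr]_a\ll\vartheta^{(q|b)_a}\,\|\varphi\|_\alpha\,\frac{g(a^{-1}q)}{g(a^{-1}b)} .
\]
\end{proposition}

\begin{proof}
Put $F=V_q^\varphi/V_b^1$ and use the Doob chain of $V_b^1$. Then $\cP F=F$ away from $q$ and $b$. For a large even integer $R$ to be chosen, let
\[
D_j=\{a'\in Q:(a'|b)_a\le jR\}\qquad(1\le j\le J:=\lfloor(q|b)_a/R\rfloor-1).
\]
If $J<1$, the claim follows from Lemma~\ref{lem:V}. Otherwise $q,b\notin D_J$. Let $o_j$ be the oscillation of $F$ on $\Ga_0\times D_j$, and let $H_j=\sup_{a'\in D_j}|F(\cdot,a')|_\alpha$.

For $a'\in D_J$, the geodesics $[a',q]$ and $[a',b]$ pass near the center of the triangle $(a,q,b)$. By Corollary~\ref{cor:ancona} and Lemma~\ref{lem:V},
\[
o_J+H_J\ll\|\varphi\|_\alpha\,g(a^{-1}q)/g(a^{-1}b).
\]
Since $[F]_a\le o_1+H_1$, it suffices to show that $o_j$ and $H_j$ contract as $j$ decreases.

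In $n=\lfloor R/\rho\rfloor$ steps, the chain cannot go from $D_j$ to the complement of $D_{j+1}$. Coupling therefore gives a constant $C_1$, independent of $R$, with
\begin{equation}\label{LY}
H_j\le C_1o_{j+1}+e^{-\alpha n}H_{j+1}.
\end{equation}

Let $m\in[a,b]$ be at distance $(j+\frac12)R$ from $a$. Start the chain over $a'\in D_j$, and let $a''$ be its first position outside $D'=\{y:(y|b)_a\le(j+1)R-\rho\}$. Then $a''\in D_{j+1}$, and $(a'|a'')_m\le2\delta_0$ for large $R$. By Proposition~\ref{prop:detour} and Lemma~\ref{lem:geom}, with probability at least $\frac12$ the chain visits $B(m,K_3)$ before it leaves $D'$.

Fix a long element $\ga_*\in\Ga$. From such a visit, steer the chain to a state $(x',m)$, and then to $(x'f\ga_*,m)$ with $f\in\mathsf F$ as in Lemma~\ref{lem:pp}. This takes a bounded number of steps, so the chain stays in $D'$ if $R$ is large. By \eqref{holder}, we can choose $\ga_*$, independently of $R$, so that
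\[
|F(x'f\ga_*,m)-F(\ga_*,m)|\le H_{j+1}/(16C_1).
\]
The whole event has probability at least some $c>0$. Stop the chain on this event, or else on leaving $D'$. Optional stopping, applied from two starting states, gives
\begin{equation}\label{doeblin}
o_j\le(1-c)\,o_{j+1}+\frac{c}{8C_1}H_{j+1}.
\end{equation}
Take $R$ so large that also $e^{-\alpha n}\le\frac14$. By \eqref{LY} and \eqref{doeblin}, the quantity $o_j+\frac c{2C_1}H_j$ is at most $1-\frac c2$ times its value at $j+1$.
\end{proof}

\part{The singularity of the Poincar\'e series}

\section{The linearized equation}

Fix a source $\varphi\in C^{\alpha_0}$ with positive infimum. Put
\[
V_\kappa=V_e^\varphi,\qquad U_\kappa=\log V_\kappa,
\]
and let $\cP_\kappa$ be the Doob operator of $V_\kappa$. From now on $\alpha=\alpha_0/2$. Choose $\beta>0$ so that Proposition~\ref{prop:harnack} holds with $\vartheta=e^{-2\beta}$ for both $\alpha$ and $\alpha_0$.

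\subsection{The nonlinear equation}
Write $\partial_hF(x,a)=F(x,ha)-F(x,a)$. Define Banach spaces $\cX$ and $\cY$ of functions on $\Ga_0\times Q$ by the norms
\begin{align*}
\|U\|_\cX&=|U(e,e)|+\sup_a\,[U]_a+\sup_{a,h}e^{\beta|a|}[\partial_hU]_a,\\
\|f\|_\cY&=\sup_a\|f(\cdot,a)\|_\alpha+\sup_{a,h}e^{\beta|a|}\|\partial_hf(\cdot,a)\|_\alpha .
\end{align*}
The space $\cY$ is a Banach algebra contained in $\cX$. Its inclusion in $\ell^\infty$ is compact, because the values of $f$ are uniformly approximated by its values at terminal segments of $x$ and $a$ of bounded length.

Summing along geodesics shows that every $U\in\cX$ satisfies $|U(x,a)|\ll1+|a|$, that $\partial_hU$ is bounded, and that
\begin{equation}\label{Xadd}
U(x,aq)=U(e,a)+U(e,q)+O_{K,U}(1)\qquad\text{if }(a^{-1}|q)\le K.
\end{equation}
The operators $\Delta_sU(x,a)=U(xs,a\pi(s))-U(x,a)$ are bounded from $\cX$ to $\cY$. Hence
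\[
\cF(z,U)=e^{-U}\bigl(\cL_ze^U+\varphi\otimes\one_e\bigr)-1
=\sum_{s\in S}\sfp(xs,s)\,e^{\Delta_sU-z(\sigma(x,s))}+(\varphi\otimes\one_e)e^{-U}-1
\]
is a holomorphic map $\fa^*_\C\times\cX\to\cY$.

We have $\partial_hU_\kappa=\log R_h$, where $R_h=V^\varphi_{h^{-1}}/V^\varphi_e$. By Lemma~\ref{lem:V} and Proposition~\ref{prop:harnack},
\begin{equation}\label{R}
R_h\asymp1,\qquad[R_h]_a\ll\vartheta^{|a|},
\end{equation}
and this holds with $\alpha_0$ in place of $\alpha$. So $U_\kappa$ is bounded for the norm defined with the larger exponents $(\alpha_0,2\beta)$. It converges pointwise to $U_1$ as $\kappa\downarrow1$, and therefore
\begin{equation}\label{cont}
U_\kappa\to U_1\quad\text{in }\cX .
\end{equation}
Finally $\cF(\kappa\psi,U_\kappa)=0$, and the derivative of $\cF$ in $U$ at this point is $-\cD_\kappa$, where
\[
\cD_\kappa=1-\cP_\kappa:\cX\to\cY .
\]
By \eqref{cont}, $\cD_\kappa\to\cD_1$ in operator norm.

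\subsection{The subcritical inverse}
The point of the next estimate is that the large factor $E(\kappa)$ multiplies only the weak norm of $f$.

\begin{proposition}\label{prop:inverse}
For $\kappa\in(1,2]$, the operator $\cD_\kappa$ is invertible, with $\cD_\kappa^{-1}f=\cG_\kappa(V_\kappa f)/V_\kappa$, and
\[
\|\cD_\kappa^{-1}f\|_\cX\ll E(\kappa)\|f\|_\infty+\|f\|_\cY .
\]
\end{proposition}

\begin{proof}
Write $V=V_\kappa$ and $E=E(\kappa)$. For $q\in Q$ and $\phi\in C^\alpha$, put $T_q\phi=V_q^{\phi V(\cdot,q)}/V$. Then $Z:=\cG_\kappa(Vf)/V$ equals $\sum_qT_qf(\cdot,q)$.

Fix $a$. Given $q$, let $m$ be a vertex of $[a,e]$ nearest to $q$, and put
\[
k=d(a,m),\qquad j=|m|=|a|-k,\qquad D=d(m,q).
\]
By Corollary~\ref{cor:ancona} and the symmetry of $g$, we have $g(a^{-1}q)g(q)/g(a)\asymp g(m^{-1}q)^2$. Factor
\[
T_q\phi=\frac{V_q^{\phi V(\cdot,q)}}{V_q^1}\cdot\frac{V_q^1}{V_e^1}\cdot\frac{V_e^1}{V}
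\]
and apply Proposition~\ref{prop:harnack} to each factor. The relevant Gromov products are $k+D$, $k$ and $|a|$, up to $O(1)$. We obtain
\begin{equation}\label{T}
\|T_q\phi\|_{\infty,a}\ll g(m^{-1}q)^2\|\phi\|_\infty,\qquad
[T_q\phi]_a\ll g(m^{-1}q)^2\bigl(\vartheta^k\|\phi\|_\infty+\vartheta^{k+D}\|\phi\|_\alpha\bigr).
\end{equation}
For fixed $m$ we have $\sum_qg(m^{-1}q)^2\le E$, and $\sum_qg(m^{-1}q)^2e^{-\beta D}\ll1$ by Proposition~\ref{prop:green}. Summing \eqref{T} gives
\begin{equation}\label{Z}
\|Z\|_{\infty,a}\ll(1+|a|)E\|f\|_\infty,\qquad[Z]_a\ll E\|f\|_\infty+\|f\|_\cY .
\end{equation}

To estimate $[\partial_hZ]_a$, put $R=R_h$ and $R_0=R(e,a)$. The operator $\cG_\kappa$ commutes with left translations of $Q$, and $V(x,ha')=R(x,a')V(x,a')$. Hence
\[
\partial_hZ=\frac{R_0}R\sum_qT_q\phi_q+\Bigl(\frac{R_0}R-1\Bigr)Z,\qquad\text{where }
\phi_q=\frac{R(\cdot,q)}{R_0}f(\cdot,hq)-f(\cdot,q).
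\]
Summing \eqref{R} along $[a,q]$ gives $\|R(\cdot,q)/R_0-1\|_\alpha\ll\vartheta^j$. Since $|q|=j+D+O(1)$,
\[
\|\phi_q\|_\infty\ll\vartheta^j\|f\|_\infty+e^{-\beta(j+D)}\|f\|_\cY,\qquad\|\phi_q\|_\alpha\ll e^{-\beta j}\|f\|_\cY .
\]
By \eqref{T},
\[
\sum_q[T_q\phi_q]_a\ll\sum_{k+j=|a|}\vartheta^k\bigl(\vartheta^jE\|f\|_\infty+e^{-\beta j}\|f\|_\cY\bigr)\ll e^{-\beta|a|}\bigl(E\|f\|_\infty+\|f\|_\cY\bigr).
\]
Every other term in the product rule for $[\partial_hZ]_a$ contains the factor $[R_0/R]_a$ or $\|R_0/R-1\|_{\infty,a}$, both of which are $O(\vartheta^{|a|})$. By \eqref{T}, \eqref{Z} and $\|\phi_q\|_\infty\ll\|f\|_\infty$, those terms are $O\bigl((1+|a|)\vartheta^{|a|}(E\|f\|_\infty+\|f\|_\cY)\bigr)$. This proves the estimate, and clearly $\cD_\kappa Z=f$.

For injectivity, note that the lifetime $\mathsf T$ of the Doob chain has finite mean $\cG_\kappa V/V$. If $\cD_\kappa W=0$, then $|W(x,a)|=|\cP_\kappa^nW(x,a)|\ll(1+|a|+n)\,\mathbb P(\mathsf T>n)\to0$.
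\end{proof}

\subsection{The critical operator}

\begin{lemma}\label{lem:positive}
If $W\in\cX$ is nonnegative, nonzero and $\cD_1W=0$, then $W(x,a)\gg_W1+|a|$.
\end{lemma}

\begin{proof}
The function $Y=WV_1$ satisfies $\cL_1Y=Y$. For $\kappa>1$ we have the coefficientwise bounds $\cL_\kappa\le e^{1-\kappa}\cL_1$ and $\cL_1-\cL_\kappa\asymp(\kappa-1)\cL_1$. Therefore
\[
Y=\cG_\kappa(\cL_1-\cL_\kappa)Y\asymp(\kappa-1)\cG_\kappa Y .
\]
In the same way $V_1-V_\kappa=\cG_\kappa(\cL_1-\cL_\kappa)V_1$, and the left side tends to $0$ pointwise as $\kappa\downarrow1$. Since $\cL_1V_1\asymp V_1$, it follows that, for each $a$,
\begin{equation}\label{small}
(\kappa-1)\sum_qg_\kappa(a^{-1}q)g_1(q)\to0 .
\end{equation}
Put $A_\kappa(a)=(\kappa-1)\sum_qg_\kappa(a^{-1}q)g_1(q)W(e,q)$. As $W(x,q)-W(e,q)$ is bounded, we obtain
\[
A_\kappa(a)-o(1)\ll Y(x,a)\ll A_\kappa(a)+o(1),
\]
where only the $o(1)$ terms depend on $a$. Since $Y\neq0$ and $A_\kappa(a)\ll_aA_\kappa(e)$, we have $c_0:=\liminf_{\kappa\downarrow1}A_\kappa(e)>0$.

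Let $m$ range over $\asymp1+|a|$ vertices of $[e,a]$, spaced by a large constant. For each $m$ and each $q'\in Q$, Lemma~\ref{lem:pp} gives $q=mfq'$ whose projection to $[e,a]$ is at bounded distance from $m$. The map $(m,q')\mapsto q$ has bounded multiplicity. Moreover $W(e,q)\ge W(e,q')-O_a(1)$, because each $\partial_hW$ is bounded. By Proposition~\ref{prop:green} and \eqref{small},
\[
A_\kappa(a)\gg\sum_mg_\kappa(a^{-1}m)g_1(m)\bigl(A_\kappa(e)-o(1)\bigr).
\]
Let $\kappa\downarrow1$ and apply Corollary~\ref{cor:ancona}. This gives $Y(x,a)\gg c_0(1+|a|)g_1(a)$.
\end{proof}

\begin{proposition}\label{prop:fredholm}
The kernel of $\cD_1$ is spanned by a function $W_0\asymp1+|a|$. Its range is the kernel of a positive linear functional $\nu$ on $\cY$ with $\nu(1)=1$.
\end{proposition}

\begin{proof}
\emph{Index.} For $\kappa$ close to $1$, Proposition~\ref{prop:inverse} shows that $A=(\cD_\kappa-\cD_1)\cD_\kappa^{-1}$ satisfies $\|Af\|_\cY\le\frac12\|f\|_\cY+C\|f\|_\infty$. For $t\in[0,1]$ this gives $\|f\|_\cY\le2\|(1-tA)f\|_\cY+2C\|f\|_\infty$. The inclusion $\cY\subset\ell^\infty$ is compact, so each $1-tA$ has finite-dimensional kernel and closed range. The index is constant along such a family \cite[Chapter~IV, \S5]{Kato}. Hence $\cD_1=(1-A)\cD_\kappa$ is Fredholm of index zero.

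\emph{Divergence.} Suppose that $E(\kappa)$ stays bounded as $\kappa\downarrow1$. Then $\cD_\kappa^{-1}$ is bounded, so $\cD_1$ is invertible. The implicit function theorem gives a real solution of $\cF(\kappa\psi,U)=0$ for some $\kappa<1$. Iterating $e^U=\cL_\kappa e^U+\varphi\otimes\one_e$ gives $V_\kappa(e,e)\le e^{U(e,e)}$, which contradicts (H3). So $E(\kappa)\to\infty$.

\emph{Kernel.} The nonnegative functions $\cD_\kappa^{-1}1/E(\kappa)$ are bounded in $\cX$, and their values at $(e,e)$ are $\asymp1$. A pointwise limit $W_0$ is a nonzero element of $\ker\cD_1$, and $W_0\asymp1+|a|$ by Lemma~\ref{lem:positive}. Given a real $W\in\ker\cD_1$, let $t$ be maximal with $W-tW_0\ge0$. If $W-tW_0\ne0$, the same lemma gives $W-tW_0\gg W_0$, contradicting maximality.

\emph{Range.} The functionals $\nu_\kappa(f)=(\cD_\kappa^{-1}f)(e,e)/(\cD_\kappa^{-1}1)(e,e)$ are probability measures. Let $\nu$ be a weak-$*$ cluster point as $\kappa\downarrow1$. For $U\in\cX$ we have $\nu_\kappa(\cD_\kappa U)=O(1/E(\kappa))\to0$, so $\nu(\cD_1U)=0$. The range has codimension one, so it equals $\ker\nu$.
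\end{proof}

\section{The square-root singularity}

For $z\in\fa^*_\C$, put $V_z=\sum_n\cL_z^n(\varphi\otimes\one_e)$ whenever the sum converges absolutely. By Proposition~\ref{prop:green} it does so for $z=\kappa\psi+i\theta$ with $\kappa\ge1$ and $\theta\in\fa^*$.

From now on $\cP=\cP_1$, and $\cP_s$ denotes its transition probabilities. We have $\nu\circ\cP=\nu$ on $\cY$. In particular the killing probability $1-\cP1$ has zero $\nu$-mean. Define
\[
\bar u=\nu\Bigl(\sum_s\cP_s\,\sigma(\cdot,s)\Bigr)\in\fa,\qquad u=\bar u/\psi(\bar u).
\]
This makes sense because $\psi(\bar u)\ge\nu(\cP1)=1$.

\begin{theorem}\label{thm:sqrt}
There is a function $S_0$, holomorphic near $0$ in $u^\perp\otimes\C$ and real on $u^\perp$, with $S_0(0)=1$, $dS_0(0)=0$ and positive definite Hessian at $0$, such that the following holds. For each $(x,a)$ there are functions $A_0,A_1$, holomorphic near $\psi$, with
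\begin{equation}\label{sqrt}
V_{z}(x,a)=A_0(z)-A_1(z)\sqrt{i\theta_0+1-S_0(i\zeta)}
\end{equation}
for $z=\psi+i(\theta_0\psi+\zeta)$ and all small $(\theta_0,\zeta)\in\R\times u^\perp$. We have $A_1(\psi)=cW_0(x,a)V_1(x,a)$, where $c>0$ is independent of $(x,a)$. For small real $\zeta$, the series $V_{S_0(\zeta)\psi+\zeta}(e,e)$ converges.
\end{theorem}

\begin{proof}
\emph{Step 1: the solution manifold.} Consider the equations
\[
\cF(\kappa\psi+\zeta,U)=0,\qquad U(e,e)=U_1(e,e)+\tau
\]
in the unknowns $(\kappa,U)$, with parameters $(\zeta,\tau)\in(u^\perp\otimes\C)\times\C$. At $(1,U_1)$ their linearization is
\[
(\dot\kappa,\dot U)\longmapsto\Bigl(-\cD_1\dot U-\dot\kappa\sum_s\cP_s\psi(\sigma(\cdot,s)),\ \dot U(e,e)\Bigr).
\]
By Proposition~\ref{prop:fredholm}, it is an isomorphism $\C\times\cX\to\cY\times\C$, since $\psi(\bar u)\ne0$ and $W_0(e,e)\neq0$. The holomorphic implicit function theorem gives a locally unique solution $(S(\zeta,\tau),U(\zeta,\tau))$, which is real for real parameters.

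\emph{Step 2: derivatives of $S$.} Differentiate along a real line through the origin with direction $(\dot\zeta,\dot\tau)\ne0$, and apply $\nu$. The first derivative gives $\dot S\psi(\bar u)+\dot\zeta(\bar u)=0$, so $\dot S=0$. Put $d_s=\Delta_s\dot U-\dot\zeta(\sigma(\cdot,s))\in\cY$. In the second derivative, $\nu$ annihilates $\cD_1\ddot U$ and the killing term, which leaves
\[
\ddot S\,\psi(\bar u)=\nu(\mathcal Q),\qquad\text{where }\mathcal Q=\sum_s\cP_s\,d_s^2 .
\]

We claim that $\nu(\mathcal Q)>0$. Along a path from $(x,a)$ to $(x\ga,a\pi(\ga))$, the $d_s$ add up to
\begin{equation}\label{defect}
\dot U(x\ga,a\pi(\ga))-\dot U(x,a)-\dot\zeta(\mu(x\ga)-\mu(x)).
\end{equation}
Suppose first that $\dot\zeta\ne0$. By (H4), some $\ga_1\in\Ga$ has $\dot\zeta(\lambda(\ga_1))\neq0$. Take $\ga=f\ga_1^j$ continuing $x$, as in Lemma~\ref{lem:pp}. Then \eqref{defect} equals $-j\dot\zeta(\lambda(\ga_1))+O(1)$.

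If $\dot\zeta=0$, then $\dot U$ is a nonzero multiple of $W_0$. Choose $q$ of length $j$ with $(a^{-1}|q)\ll1$, and $\ga$ of length $O_j(1)$ continuing $x$ with $\pi(\ga)=q$. By \eqref{Xadd}, the modulus of \eqref{defect} is at least $cj-O(1)$.

In both cases, fix $j$ so large that \eqref{defect} has modulus at least $1$ for every $(x,a)$. Steering then gives $n$ and $c'>0$ with $\sum_{k<n}\cP^k\mathcal Q\ge c'$ everywhere. Hence $n\nu(\mathcal Q)\ge c'$. So $S$ has a critical point at $0$ with positive definite Hessian.

\emph{Step 3: the fold.} Let $\tau_0(\zeta)$ solve $\partial_\tau S=0$, and put $S_0(\zeta)=S(\zeta,\tau_0(\zeta))$. Then $S_0$ has the stated properties, and
\[
S(\zeta,\tau)=S_0(\zeta)+\tilde\tau^2,
\]
where $\tilde\tau$ is a holomorphic coordinate replacing $\tau$, with $\partial\tilde\tau/\partial\tau>0$ at the origin. For real parameters, $e^{U(\zeta,\tau)}$ is a positive solution of the linear equation. It therefore dominates the Green function, which proves the last assertion.

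For $z=\kappa\psi+\zeta$ near $\psi$ with $\operatorname{Re}(\kappa-S_0(\zeta))>0$, let $U^z$ be the solution with $\tilde\tau=-\sqrt{\kappa-S_0(\zeta)}$. For real $\kappa>1$ close to $1$, local uniqueness and \eqref{cont} give $U^{\kappa\psi}=U_\kappa$. The sign of $\tilde\tau$ is correct because $V_\kappa(e,e)<V_1(e,e)$.

Fix such a $\kappa$. For $z$ close to $\kappa\psi$, and with $\e$ small,
\[
|\cL_z^ne^{U^z}(x,a)|\ll_ae^{\e n}\cL_\kappa^nV_\kappa(x,a)\le e^{(\e+1-\kappa)n}V_1(x,a)\to0 .
\]
Iterating the linear equation then gives $e^{U^z}=V_z$. Since $\operatorname{Re}S_0(i\zeta)\le1$ for small real $\zeta$, both sides are real analytic along $z=\kappa\psi+i\theta$ for $\theta$ in a fixed small ball. So they agree on that ball. Now let $\kappa\downarrow1$, and split $e^{U(x,a)}$ into its even and odd parts in $\tilde\tau$. This gives \eqref{sqrt}. The formula for $A_1(\psi)$ holds because $\partial_\tau U=W_0/W_0(e,e)$ at the origin.
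\end{proof}

\section{Nonzero frequencies}

\begin{proposition}\label{prop:freq}
For each $(x,a)$, the function $\theta\mapsto V_{\psi+i\theta}(x,a)$ is real analytic on $\fa^*\smallsetminus\{0\}$.
\end{proposition}

\begin{proof}
The operators $\cP^{(z)}F=\cL_z(V_1F)/V_1$ on $\ell^\infty(Q;C^\alpha)$ depend holomorphically on $z$. Fix $z=\psi+i\theta$ with $\theta\ne0$. Then $\cP^{(z)}$ does not increase the supremum norm. Under the coupling, the phases of two identical trajectories differ by $O_\theta(e^{-\alpha\ell(x)})$. Therefore
\begin{equation}\label{LY2}
\|(\cP^{(z)})^nF\|\le C_\theta\|F\|_\infty+e^{-\alpha n}\|F\| ,
\end{equation}
and the spectral radius is at most $1$.

Suppose that $1$ is in the spectrum. It then lies on the boundary of the spectrum, so it is an approximate eigenvalue. By \eqref{LY2}, there is a bounded sequence $F_k$ with $\|F_k\|_\infty=1$ and $\cP^{(z)}F_k-F_k\to0$. Choose $(x_k,a_k)$ with $|F_k(x_k,a_k)|\to1$.

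For each $n$, the number $F_k(x_k,a_k)$ is, up to $o(1)$, an average over $n$-step paths of numbers of modulus at most $1$. So the term of any path of probability $\gg1$ is asymptotically equal to it. By steering, if the $\ga_k\in\Ga$ are bounded and continue $x_k$, then
\[
e^{-i\theta(\mu(x_k\ga_k)-\mu(x_k))}F_k(x_k\ga_k,a_k)-F_k(x_k,a_k)\to0 .
\]
Let $\ga\in\Ga$ have infinite order. Apply this to $f_k\ga^j$ and $f_k\ga^{j+1}$, with $f_k\in\mathsf F$ chosen for both by Lemma~\ref{lem:pp}. By \eqref{holder}, uniformly in $k$,
\[
F_k(x_kf_k\ga^{j+1},a_k)-F_k(x_kf_k\ga^j,a_k)=O(e^{-cj}),\qquad\sigma(x_kf_k\ga^j,\ga)=\lambda(\ga)+O(e^{-cj}).
\]
Letting $k\to\infty$ and then $j\to\infty$ gives $e^{i\theta(\lambda(\ga))}=1$. This contradicts (H4).

Hence $(1-\cP^{(z')})^{-1}$ is holomorphic for $z'$ near $z$. For $z'=\kappa\psi+i\theta'$ with $\kappa>1$, summing the Neumann series in the supremum norm gives
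\[
V_{z'}=V_1\cdot(1-\cP^{(z')})^{-1}\bigl((\varphi\otimes\one_e)/V_1\bigr).
\]
Let $\kappa\downarrow1$ to conclude.
\end{proof}

\part{Local limits, counting and matrix coefficients}

\section{Proof of the local limit theorem}

\subsection{Fourier inversion}
Fix $\varphi$ and $(x,a)$. By \eqref{V}, $V_{\psi+i\theta}(x,a)=\int e^{-i\theta}\,d\mathfrak m$, where $\mathfrak m$ is the finite positive measure
\[
\mathfrak m=\sum_{\pi(\ga)=a^{-1}}\sfP(x,\ga)\,e^{-\psi(\sigma(x,\ga))}\varphi(x\ga)\,\delta_{\sigma(x,\ga)}
\]
on $\fa$. Here $\delta_v$ is the Dirac mass at $v$.

\begin{proposition}\label{prop:inversion}
There are a positive definite quadratic form $I$ on $\ker\psi$ and $c>0$, both independent of $(x,a)$, such that for $F\in C_c(\fa)$, uniformly in $w\in\ker\psi$,
\[
t^{\frac{r+2}2}\int F(v-tu-\sqrt t\,w)\,d\mathfrak m(v)=c\,W_0(x,a)V_1(x,a)\,e^{-I(w)}\int F\,dv+o(1).
\]
Moreover $u$ and $I$ do not depend on $\varphi$.
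\end{proposition}

\begin{proof}
First let $F(v)=\int e^{-i\theta(v)}\tilde F(\theta)\,d\theta$ with $\tilde F\in C_c^\infty(\fa^*)$. Writing $\theta=\theta_0\psi+\zeta$, the integral on the left equals
\[
\int e^{i\theta_0t+i\sqrt t\,\zeta(w)}\,\tilde F(\theta)\,V_{\psi+i\theta}(x,a)\,d\theta .
\]
By Theorem~\ref{thm:sqrt} and Proposition~\ref{prop:freq}, the product $\tilde FV_{\psi+i\theta}(x,a)$ is the sum of a function in $C_c^\infty$ and of
\[
-\Xi(\theta_0,\zeta)\sqrt{i\theta_0+b(\zeta)},\qquad b(\zeta)=1-S_0(i\zeta).
\]
Here $\Xi$ is smooth and supported near $0$, with $\Xi(0)=\tilde F(0)A_1(\psi)$. The smooth summand contributes $O(t^{-N})$ for every $N$. Also $b(\zeta)=J(\zeta)+O(\|\zeta\|^3)$ for a positive definite quadratic form $J$, so $\operatorname{Re}b\gg\|\zeta\|^2$ on the support of $\Xi$.

For $\operatorname{Re}y\ge0$ we have $-\sqrt y=\frac1{2\sqrt\pi}\int_0^\infty(e^{-yt'}-1)t'^{-3/2}dt'$. The functions $\check\Xi_\zeta(t)=\int e^{i\theta_0t}\Xi(\theta_0,\zeta)\,d\theta_0$ are uniformly Schwartz. The integral over $\theta_0$ is therefore
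\[
\frac1{2\sqrt\pi}\int_0^\infty\bigl(e^{-bt'}\check\Xi_\zeta(t-t')-\check\Xi_\zeta(t)\bigr)t'^{-3/2}\,dt' .
\]
Up to $O(t^{-N})$, only the first term on the range $|t'-t|\le t/2$ contributes. The mean value theorem shows that the integral equals
\[
\sqrt\pi\,t^{-3/2}\Bigl(\Xi(0,\zeta)e^{-b(\zeta)t}+O\bigl((\|\zeta\|^2+t^{-1})e^{-c't\|\zeta\|^2}\bigr)\Bigr)+O(t^{-N})
\]
for some $c'>0$. Multiply by $e^{i\sqrt t\,\zeta(w)}$, substitute $\zeta=\zeta'/\sqrt t$, and integrate. By dominated convergence the result is, uniformly in $w$,
\[
t^{-\frac{r+2}2}\Bigl(\sqrt\pi\,\Xi(0)\int_{u^\perp}e^{i\zeta'(w)-J(\zeta')}\,d\zeta'+o(1)\Bigr).
\]
This is the asserted formula for such $F$.

Next choose a strictly positive $F_0$ of this type. The formula applies to every $F_0e^{i\theta}$. Along any sequence $(t_n,w_n)$ for which $e^{-I(w_n)}$ converges, L\'evy's continuity theorem shows that the rescaled translates of $\mathfrak m$, multiplied by $F_0$, converge weakly. This proves the formula for all $F\in C_c(\fa)$.

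Finally, the measures $\mathfrak m$ for two sources are comparable. By the uniformity in $w$, they have the same $u$. Their Gaussians are then comparable on all of $\ker\psi$, so they have the same $I$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:llt}}
Part (3) is contained in Theorem~\ref{thm:sqrt}.

For (1), let $\varphi'\in C(\overline\Ga_0)$. For $\ell(\ga)>n$, let $x(\ga)$ be the first point with $\ell\le n$ on the descending chain from $\ga$. By the Morse lemma, $\varphi'(x(\ga))-\varphi'(\ga)\to0$ uniformly as $n\to\infty$. Moreover
\[
\mathbb E\,\varphi'(x(\ga))=\sum_{\ell(x)\le n<\ell(xs)}\varphi'(x)\,\sfp(xs,s)\,\sfP\bigl(xs,(xs)^{-1}\ga\bigr)
\]
is a finite sum. Hence $\sum_{\pi(\ga)=q}e^{-\ell(\ga)}\varphi(\ga)\,\mathbb E\varphi'(x(\ga))\,\delta_{\mu(\ga)}$ is a finite linear combination of translates of the measures $\mathfrak m$ for the states $(xs,q^{-1}\pi(xs))$. Proposition~\ref{prop:inversion} applies to each of them.

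The functions $\ga\mapsto\varphi(\ga^{-1})$, for positive sources $\varphi$, span a space containing the Lipschitz functions on $\overline\Ga_0$. Approximation errors are controlled by the case $\varphi=\varphi'=1$. So the limit in (1) exists for all $\Phi$ and is given by a finite positive measure $\omega_q$, which is carried by $\partial\Ga_0\times\partial\Ga_0$. Taking $\varphi=1$ and the state $(e,q^{-1})$ gives
\begin{equation}\label{mass}
\|\omega_q\|\asymp(1+|q|)\,g_1(q).
\end{equation}

For (2), fix $\ga_0$ with $\pi(\ga_0)=q$. By (H1), $\mu(\ga_0\ga)-\mu(\ga)$ extends continuously to $\ga\in\overline\Ga_0$, and $\mu(\ga\ga_0^{-1})-\mu(\ga)$ extends continuously as a function of $\ga^{-1}$. Let $T$ be the operation on measures on $\partial\Ga_0$ that multiplies by the extension of $e^{\ell(\ga)-\ell(\ga_0\ga)}$ and pushes forward by $\ga_0$. The substitutions $\ga\mapsto\ga_0\ga$ and $\ga\mapsto\ga\ga_0^{-1}$ in (1), together with (H2), give
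\[
\omega_q=(T\otimes1)\omega_e,\qquad\omega_{q^{-1}}=(1\otimes T)\omega_e,\qquad\omega_e=(T\otimes T)\omega_e .
\]
If $\omega_e$ were a product, we would have $\|\omega_q\|\|\omega_{q^{-1}}\|=\|\omega_e\|^2$ for all $q$. By \eqref{mass} and Proposition~\ref{prop:green}, the sphere of radius $n$ in $Q$ would then have $O(n^2)$ elements. This is impossible, since $Q$ is non-elementary. \qed

\section{Orbital counting and matrix coefficients}

\subsection{Proof of Theorems~\ref{thm:count} and~\ref{thm:manifold}}
For Theorem~\ref{thm:count}, conjugate so that $o=K$. The set
\[
\mathscr C=\Bigl\{z\in\fa^*:\sum_{\ga\in\Ga}e^{-z(\mu(\ga))}<\infty\Bigr\}
\]
is nonempty, convex and $\opp$-invariant. Let $\psi$ be the unique element of minimal norm in its closure. Then $\psi\circ\opp=\psi$, and $\psi\neq0$ because $\Ga$ contains a free semigroup.

The set $\mathscr C$ is stable under adding forms that are nonnegative on $\fa^+$. By minimality, the vector dual to $\psi$ lies in $\fa^+$, so $\psi$ is positive on $\operatorname{int}\fa^+$. It follows that $\kappa\psi\in\mathscr C$ for $\kappa>1$, while minimality excludes $\kappa<1$. Thus $\psi$ is critical, and Theorem~\ref{thm:llt} applies by Lemma~\ref{lem:examples}.

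By Theorem~\ref{thm:llt}(3) and minimality, $\psi$ is orthogonal to $u^\perp$. Hence $u$ is orthogonal to $\ker\psi$, and $\|u\|=1/\delta$ with $\delta:=\|\psi\|$. The same statements are trivially true in the setting of Theorem~\ref{thm:manifold}.

Write $v=tu+w$ with $w\in\ker\psi$. For $t\ge0$, the condition $\|v\|\le T$ reads
\[
t\le\delta\sqrt{T^2-\|w\|^2},
\]
and the right side is at most $\delta T-\delta\|w\|^2/(2T)$. The counting function is the integral of $e^t$ over this region against the finite measure $\sum_{\ga\in\Ga}e^{-\ell(\ga)}\delta_{\mu(\ga)}$. By Theorem~\ref{thm:llt}(1), this measure gives mass $O(t^{-(r+2)/2})$ to every unit cube at height $t\ge1$.

Consequently, for each $\e>0$ there is $A$ such that the points with $t<\delta T-A$ or $\|w\|>A\sqrt T$ contribute at most $\e e^{\delta T}T^{-3/2}$ for large $T$. On the remaining region Theorem~\ref{thm:llt}(1) applies uniformly. Normalizing $dv=dt\,dw$, we obtain
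\[
\#\{\ga\in\Ga:\|\mu(\ga)\|\le T\}\sim\frac{\|\omega_e\|\,e^{\delta T}}{(\delta T)^{(r+2)/2}}\int_{\ker\psi}e^{-\frac{\delta\|w\|^2}{2T}-\frac{I(w)}{\delta T}}\,dw .
\]
The integral is a constant multiple of $T^{(r-1)/2}$. This proves the asymptotic formula and shows that $\delta$ is the critical exponent of $\Ga$. \qed

\subsection{Proof of Theorem~\ref{thm:mixing}}
Apply Theorem~\ref{thm:llt}. Part (1) shows that $u\in\mathscr L$, so $u\in\operatorname{int}\fa^+$. Put $v=tu+\sqrt t\,w$, and write $f_i(\Ga g)=\sum_{\ga\in\Ga}F_i(\ga g)$ with $F_i\in C_c(G)^M$. The matrix coefficient equals
\[
\sum_{\ga\in\Ga}\int_GF_1(\ga^{-1}ga_v)F_2(g)\,dg .
\]
Write $\ga=k_1a_{v+v'}k_2^{-1}$, where $v+v'=\mu(\ga)$. Only bounded $v'$ contribute. The cosets $k_1M$ and $k_2M$ extend continuously to functions of $\ga\in\overline\Ga_0$ and of $\ga^{-1}\in\overline\Ga_0$, and these extensions are injective on $\partial\Ga_0$ \cite{KLP,BPS}.

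Let $N$ and $\check N$ be the horospherical subgroups given by the positive and negative roots. Substitute
\[
g=k_1\,(a_v\check na_{-v})\,m\,a_y\,n,\qquad dg=e^{\varrho(y)-\varrho(v)}\,d\check n\,dm\,dy\,dn .
\]
On the support of the integrand, both $k_1^{-1}g$ and $a_{-v}k_1^{-1}ga_v$ are bounded. For large $t$, this keeps $\check n$, $y$ and $n$ in fixed compact sets. Since $a_v\check na_{-v}\to e$ and $a_{-v}na_v\to e$, the integral multiplied by $e^{\varrho(v)}$ equals, up to a uniform $o(1)$,
\[
\Psi(v',k_1,k_2)=\int F_1(k_2a_{-v'}\check na_y)\,F_2(k_1a_yn)\,e^{\varrho(y)}\,d\check n\,dy\,dn .
\]
Here $m$ has been integrated out using $M$-invariance. The function $\Psi$ is continuous and compactly supported on $\fa\times K/M\times K/M$.

Theorem~\ref{thm:llt}(1), applied to $e^{\psi(v')}\Psi$, gives the required limit with $\mathfrak B(f_1,f_2)=\int e^{\psi(v')}\Psi\,dv'\,d\omega_e$. Conjugating $\check n$ by $a_{-v'}$ and using $y-v'$ as a new variable, we get
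\[
\mathfrak B(f_1,f_2)=\int\Bigl(\int F_1(k_2\check na_y)e^{(\varrho-\psi)(y)}d\check n\,dy\Bigr)\Bigl(\int F_2(k_1a_yn)e^{\psi(y)}dy\,dn\Bigr)\,d\omega_e .
\]
By the Iwasawa decomposition, each bracket ranges over all continuous functions on $K/M$ as $F_i$ varies. Hence $\mathfrak B$ is positive and nonzero, and it does not factor, by Theorem~\ref{thm:llt}(2). \qed

\end{document}
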